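\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Gt}{\widetilde{G}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Separable $C^*$-algebras with no strong shape system, and almost multiplicative deformations of representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Blackadar asked in 1985 whether every separable $C^*$-algebra is an inductive limit of semiprojective $C^*$-algebras. We show that the answer is no, even if weakly semiprojective algebras are allowed. The full and reduced $C^*$-algebras of an explicit finitely presented group are counterexamples, so a counterexample can be simple, exact and monotracial.

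The proof attaches a set of real numbers to a late term of an inductive system, using Kazhdan projections and projective representations. This set is non-empty and proper. A cut-and-paste construction of approximate representations shows that it would be all of $\R$ if the term were weakly semiprojective.
\end{abstract}

\tableofcontents

\section{Introduction}

Semiprojective $C^*$-algebras are the noncommutative counterparts of absolute neighbourhood retracts. Classical shape theory starts from the fact that a compact metric space is an inverse limit of such retracts. When Blackadar set up shape theory for $C^*$-algebras, he asked whether every separable $C^*$-algebra is an inductive limit of semiprojective ones \cite[4.4]{Bla}. The question is Problem LXXXVIII(1) in the list of Schafhauser, Tikuisis and White \cite{STW}. An algebra that is such a limit is said to have a \emph{strong shape system}. This paper answers the question in the negative.

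\subsection{Inductive limits of semiprojective algebras}

A separable $C^*$-algebra $P$ is \emph{weakly semiprojective} if every $*$-homomorphism $P\to\prod_kB_k/\bigoplus_kB_k$ lifts to a $*$-homomorphism $P\to\prod_kB_k$. Every semiprojective algebra has this property.

\begin{theorem}\label{main}
There is a finitely presented, residually finite, exact, $C^*$-simple group $G$ with the following property. Let $A$ be a separable $C^*$-algebra that admits $*$-homomorphisms
$$
C^*(G)\to A\to L(G)\,\overline{\otimes}\,\mathcal{B}(\ell^2)
$$
whose composition is $g\mapsto\lambda_g\otimes p$ for a non-zero projection $p$. Then $A$ is not the inductive limit of a sequence of weakly semiprojective $C^*$-algebras.
\end{theorem}

The connecting maps are not assumed to be injective, surjective or unital.

\begin{corollary}\label{main cor}
None of the following separable $C^*$-algebras is an inductive limit of weakly semiprojective $C^*$-algebras, and none is shape dominated by an algebra with a strong shape system:
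\begin{enumerate}[(i)]
\item $C^*(G)$;
\item $C^*_r(G)$, which is simple and exact and has a unique tracial state;
\item $C^*_r(G)\otimes_{\min}B$, for any separable $B$ containing a non-zero projection, such as $\mathcal{O}_2$ or the compact operators;
\item the residually finite-dimensional $C^*$-algebra generated by the direct sum of the regular representations of the finite quotients of $G$.
\end{enumerate}
\end{corollary}

\begin{remark}
The earlier work on the question that we know of is positive. Loring and Shulman \cite{LS} showed that cones over separable $C^*$-algebras are inductive limits of projective algebras. Thiel extended this to all algebras of trivial shape \cite{Th1}, and proved that having a strong shape system passes from an algebra to any algebra that it shape dominates \cite{Th2}. The algebras in Theorem \ref{main} are not nuclear, and we do not decide the question for nuclear or for commutative $A$.
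\end{remark}

\subsection{Deformation and cutting techniques}

The group $G$ acts on a product of two trees, with Kazhdan stabilizers. Suppose $A=\varinjlim P_n$, and let $P$ be a late term. We study representations of $P$ that commute with a projective representation of $G$, whose multiplier depends on a real parameter called the flux. We require that the Kazhdan projections of a square and of its four vertices have the same non-zero image. This is possible at flux $0$ and impossible at flux $\pi/4$.

Tensoring with a suitable representation changes the flux slightly, but it also creates unwanted vectors fixed by the stabilizer of the square. We separate these from the original fixed vectors by an almost central positive contraction. We then replace the part of the representation that contains them by one with no fixed vectors. The result is an almost multiplicative completely positive map, which weak semiprojectivity corrects to a representation. The permitted change of flux is uniform, so iteration gives a contradiction.

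Several of the ideas have earlier sources. Ioana, Spaas and Wiersma \cite{ISW} used property (T) and projective representations to obstruct completely positive lifts. The representations attached to trees are those of Pytlik and Szwarc \cite{PS}. The cutting argument uses quasicentral approximate units \cite{Arv2} in the manner of Voiculescu \cite{Voi}, and a separation argument of a type used by Kirchberg and R\o rdam \cite{KR}. The main estimate is a spectral gap argument in the style of Popa \cite{Pop}, combined with a quadratic variation bound like that for F\"ollmer's drift \cite{Fol}. It is an operator relative of the fact that sparse factor of iid sets are nearly hyperfinite, for which see \cite{CI,CMP,Fra}.

\subsection{Outline of paper}

Section \ref{group sec} introduces the group and the set of admissible fluxes. Section \ref{gap sec} proves the spectral gap estimate. Section \ref{cap sec} gives the cutting argument, and is the only place where a lifting property is used. Section \ref{def sec} builds the deformation, and Section \ref{main sec} deduces the results above.

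Hilbert spaces are separable, and inner products are linear in the first variable. We write $[\xi]$ for the projection onto a unit vector $\xi$.

\section{The group and its admissible fluxes}\label{group sec}

In this section we construct $G$ and a central extension $\Gt$, and extract from an inductive system the data that we will use.

Let $M$ be an order in a central division algebra of degree three over $\mathbb{Q}$. The elements of $M$ of reduced norm one form a lattice in $SL_3(\R)$. Choose a torsion-free subgroup $\Lambda$ of finite index in this lattice with $\Lambda\subseteq1+2M$. Let $\Gamma:=M\rtimes\Lambda$, where $\Lambda$ acts by left multiplication. As $\Gamma$ is a lattice in $M_3(\R)\rtimes SL_3(\R)$, both $\Lambda$ and $\Gamma$ have property (T); see \cite[Sections 1.4 and 1.7]{BHV}. Since $\Lambda$ acts trivially on $M/2M$, there is a surjection $\Gamma\to\Z/2$ that is trivial on $\Lambda$.

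Let $G_0:=\Gamma_0*_\Lambda\Gamma_1$, where $\Gamma_0$ and $\Gamma_1$ are copies of $\Gamma$. Write $E$ for the edge set of the Bass--Serre tree and $d$ for its metric. The base edge $h_0$ has stabilizer $\Lambda$, and its endpoints $o,o'$ have stabilizers $\Gamma_0,\Gamma_1$. For $h\in E$, let $v(h)$ be the endpoint of $h$ in the orbit of $o$.

Let $G_0$ act on $\Z$, with $\Gamma_i$ acting through $\Z/2$ by reflection in $i$. There is an equivariant map $\chi$ from the vertices to $\Z$ with $\chi(o)=0$ and $\chi(o')=1$. It takes neighbours to neighbours.

\begin{definition}
Let $G$ be the index two subgroup of $G_0\times G_0$ that preserves the orientation of $\Z^2$. Thus $g\in G$ acts by $n\mapsto\epsilon_gn+a_g$ with $\epsilon_g=\pm1$. Let $\Gt$ be the set $G\times\Z$ with product
$$
(g,l)(g',l'):=(gg',\,l+l'+a_g\wedge\epsilon_ga_{g'}),
$$
where $\wedge$ is the determinant. Let $c$ be the central element $(1,1)$. Put $F:=\Lambda\times\Lambda$, and write $\Lambda_1,\Lambda_2$ for its two factors. Let $G_1,\dots,G_4$ be the four groups $G\cap(\Gamma_i\times\Gamma_j)$.
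\end{definition}

Each $G_j$ contains $F$ and has property (T). It fixes a point of $\Z^2$, so the cocycle vanishes on it. We therefore regard it as a subgroup of $\Gt$ through $g\mapsto(g,0)$.

\begin{lemma}\label{group lem}
\begin{enumerate}[(i)]
\item Only the identity of $G_0$ fixes two distinct edges.
\item Every non-trivial element of $G$ has infinitely many $F$-conjugates.
\item The subgroup of $\Gt$ generated by $G_1,\dots,G_4$ contains $c^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element that fixes two edges fixes two adjacent edges. So (i) follows from the fact that $\Lambda$ acts freely on the non-zero points of $\Gamma/\Lambda=M$.

Suppose that $g\in G_0$ commutes with a finite index subgroup of $\Lambda$. That subgroup fixes $h_0$ and $gh_0$, so $g\in\Lambda$ by (i). Borel density then gives $g=1$. This proves (ii).

For (iii), choose $\gamma_i\in\Gamma_i$ acting as a reflection. The elements
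$$
(\gamma_0,\gamma_0),\quad(\gamma_1,\gamma_0^{-1}),\quad(\gamma_1^{-1},\gamma_1),\quad(\gamma_0^{-1},\gamma_1^{-1})
$$
have product $1$ in $G$. They have $\epsilon_g=-1$, and $a_g=(0,0),(2,0),(2,2),(0,2)$ respectively. Hence their product in $\Gt$ is $c^{-4}$.
\end{proof}

For $t\in\R$, let $N_t$ be the von Neumann algebra generated by the representation of $\Gt$ induced from the character $c\mapsto e^{it}$. A \emph{module of flux $t$} is a representation $\rho$ of $\Gt$ that extends to a normal representation of $N_t$.

A \emph{partition} of a Hilbert space is a family of orthogonal projections with sum $1$. It is \emph{covariant} if the group in question permutes it according to its action on the index set. By imprimitivity, a representation with $\rho(c)=e^{it}$ is a multiple of the induced one exactly when it has a covariant partition $(p_g)_{g\in G}$. Every module is a direct summand of such a multiple. Consequently, tensoring a module of flux $t$ with any representation in which $c=e^{i\eta}$ gives a module of flux $t+\eta$.

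\begin{definition}
Let $P$ be a separable $C^*$-algebra. A \emph{pair of flux $t$} is a module $(\HH,\rho)$ of flux $t$ together with a possibly degenerate $*$-homomorphism $\pi:P\to\MM:=\rho(\Gt)'$. We extend $\pi$ unitally to the forced unitization $P^+$. We write $x^\pi$ for the operator on $\HH$ defined by $x\in P\otimes_{\max}C^*(\Gt)$.

Commuting representations of $P$ and $F$ are \emph{$\Lambda$-free} if, for $i=1$ or $i=2$, there is a $\Lambda_i$-covariant partition that is indexed by a free $\Lambda_i$-set and commutes with $P$.
\end{definition}

\begin{lemma}\label{data}
Let $A$ be as in Theorem \ref{main}, and suppose $A=\varinjlim P_n$ with each $P_n$ separable. Then for some $P=P_n$ there are a projection $y\in P\otimes_{\max}C^*(F)$ and projections $y_1,\dots,y_4\leq y$ in $P\otimes_{\max}C^*(\Gt)$ such that the following hold.
\begin{enumerate}[(i)]
\item The projection $y$ vanishes in every $\Lambda$-free representation.
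\item Call $t$ \emph{admissible} if some pair of flux $t$ has $y_1^\pi=\dots=y_4^\pi=y^\pi\neq0$. Then $0$ is admissible, and $\pi/4$ is not.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $u_g\in A$ for the image of $g\in G$. Let $\bar y$ and $\bar y_j\leq\bar y$ be the images of the Kazhdan projections of $F$ and $G_j$ under $g\mapsto u_g\otimes g$. Maximal tensor products commute with inductive limits, so these lift to projections $y$ and $y_j\leq y$ at some stage.

Choose a finite set $S\subseteq\Lambda$ with $\beta:=\||S|^{-1}\sum_{g\in S}\lambda_g\|<1$. For $g$ in either copy of $S$ in $F$ we have $(u_g\otimes g)\bar y=\bar y$. So at all late stages there are contractions $x_g\in P$ with $\|(x_g\otimes g)y-y\|<1-\beta$. In a $\Lambda$-free representation, the average of the $x_g\otimes g$ over the relevant copy of $S$ has norm at most $\beta$, as one sees by replacing each component of a vector by its norm. This gives (i).

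Let $A$ act on $\ell^2(G)\otimes\ell^2$ as in the hypothesis, and let $\rho$ be the right regular representation. By Lemma \ref{group lem}(ii), $\bar y$ and all the $\bar y_j$ act as $[\delta_1]\otimes p$. So $0$ is admissible.

Modulo the ideal generated by the $\bar y-\bar y_j$, Lemma \ref{group lem}(iii) gives $(1\otimes c^4)\bar y=\bar y$. This quotient is the inductive limit of the corresponding quotients at finite stages. So at all late stages $\|(1\otimes c^4)y-y\|<2$ modulo the ideal generated by the $y-y_j$. At flux $\pi/4$ we have $\rho(c)^4=-1$, so this flux is not admissible.
\end{proof}

From now on $P$, $y$ and $y_1,\dots,y_4$ are fixed as in the lemma. We also fix unitaries $w_0=1,w_1,w_2,\dots$ in $P^+$ that have dense span and form a set closed under adjoints.

\begin{definition}
A pair is \emph{null} if $y^\pi=0$. A \emph{test} of length $m$ and flux $t$ is a tuple of contractions $b_0,\dots,b_m\in N_t\,\overline\otimes\,\mathcal{B}(\ell^2)$. For each pair of flux $t$ it defines a self-adjoint operator
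$$
T^\pi:=\re\sum_{i=0}^m\pi(w_i)b_i
$$
on $\HH\otimes\ell^2$. The test is \emph{negative} if $T^\pi\leq0$ for every null pair of flux $t$.
\end{definition}

\section{A spectral gap estimate}\label{gap sec}

In this section we show that an almost central operator which is spread thinly over the tree almost annihilates the positive part of every negative test.

Throughout the section, $G$ acts on the tree through a fixed one of its two coordinates. We fix a pair $(\HH,\pi,\rho)$ with commuting covariant partitions $(p_g)_{g\in G}$ and $(Q_h)_{h\in E}$, and we assume that the $Q_h$ commute with $\pi(P)$. We write $w$ for $\pi(w)$. For $r\geq0$ consider the Schur multiplier
$$
\Phi_r(a):=\sum_{h,h'}e^{-r\,d(v(h),v(h'))}Q_haQ_{h'},
$$
and for a vertex $x$ put $n_{x,r}:=\sum_he^{-r\,d(x,v(h))/2}Q_h$.

\begin{lemma}\label{schur}
The $\Phi_r$ form a semigroup of unital completely positive maps on $\MM$, and $r\mapsto\Phi_r$ is locally Lipschitz in norm on $(0,\infty)$. For $a\geq0$ and $r>0$,
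$$
\|\Phi_r(a)\|\leq2\sup_x\|n_{x,r}an_{x,r}\|.
$$
\end{lemma}

\begin{proof}
Fix an end of the tree, and let $u=u_0,u_1,\dots$ be the ray from a vertex $u$ to that end. The unit vectors $\beta_r(u):=(1-e^{-2r})^{1/2}\sum_ke^{-rk}\delta_{u_k}$ have inner products $e^{-r\,d(u,u')}$. They are locally Lipschitz in $r$, uniformly in $u$. This gives the first assertions.

It also gives $\Phi_r(a)=\sum_x\gamma_xn_{x,r}an_{x,r}\gamma_x$. Here $\gamma_x$ is $(1-e^{-2r})^{1/2}n_{x,r}$ cut down to those $h$ for which $x$ lies on the ray from $v(h)$. As $\sum_x\gamma_x^2=1+e^{-r}\leq2$, the inequality follows.
\end{proof}

For $0<z<1$, let $K_z$ be the Hilbert space spanned by vectors $\xi_x$, indexed by the vertices, with $\langle\xi_x,\xi_{x'}\rangle=z^{d(x,x')}$. The group $G_0$ acts on $K_z$ by permuting these vectors.

\begin{proposition}\label{gap}
For $m\geq0$ and $\epsilon>0$ there is a constant $C$, depending only on $m$ and $\epsilon$, with the following property. Let $T^\pi$ come from a negative test of length $m$, and let $\zeta_0$ be a unit vector in its spectral subspace for $[\epsilon,\infty)$. Let $e\in\MM$ be a positive contraction, and put $\kappa:=\max_{i\leq m}\|[e,w_i]\|$. Then for $0<r_0<r_1<1$,
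$$
\langle e\zeta_0,\zeta_0\rangle\leq C\Big(\|e-\Phi_{r_0}(e)\|+\|\Phi_{r_1}(e)\|+\kappa\sqrt{\log(r_1/r_0)}+\sqrt{r_1}\Big).
$$
\end{proposition}

The proof needs three lemmas. In the rest of the section, $C$ denotes constants that depend only on $m$ and $\epsilon$, and $W:=\{w_i,w_i^*\mid i\leq m\}$.

\begin{lemma}\label{state}
There is a normal state $\psi$ on $\MM$ with $\langle a\zeta_0,\zeta_0\rangle\leq C\psi(a)$ for $a\geq0$, such that every $\psi'=\psi\circ\Phi_r$ satisfies the following.
\begin{enumerate}[(i)]
\item $\psi'(w^*aw)\leq C\psi'(a)$ for $w\in W$ and $a\geq0$.
\item For every $\Gt$-equivariant operator $X$ from $\HH$ to a $\Lambda$-free pair of the same flux,
$$
\psi'(X^*X)\leq C\sum_{w\in W}\psi'(|Xw-wX|^2).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $T':=(T+m+1)/(m+1+\epsilon/2)$ in any pair. In a null pair $\|T'\|\leq1-2\delta$, where $\delta>0$ depends only on $m$ and $\epsilon$. On the spectral subspace containing $\zeta_0$ we have $T'\geq1+2\delta$. Thus $\zeta_1:=\sum_{k\geq0}(T')^{-k}\zeta_0\otimes\delta_k$ has norm at most $C$. It is fixed by $T'\otimes L$, where $L$ is the backward shift.

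Let $\gamma:=\delta/|W|$, and put $\zeta:=\sum_u\gamma^{|u|}u\zeta_1\otimes\delta_u$, where $u$ runs over all words in the alphabet $W$. Then $1\leq\|\zeta\|\leq C$. With $S_w\delta_u:=\delta_{wu}$ we have $w\zeta=\gamma^{-1}S_w^*\zeta$, and $\zeta$ is fixed by
$$
S:=T'\otimes L\otimes[\delta_\varnothing]+\gamma\sum_{w\in W}w\otimes1\otimes S_w.
$$
This operator has the form $\sum_{w\in W}wB_w$, with $B_w\in N_t\,\overline\otimes\,\mathcal{B}(\ell^2)$ of norm at most $C$. It has norm at most $1-\delta$ in every null pair.

Let $\psi$ be the state defined by $\zeta/\|\zeta\|$. The domination is clear, and (i) holds for $\psi$ because $S_w$ commutes with $\MM$. A $\Lambda$-free pair is null, so the identity
$$
(1-S)X\zeta=\sum_wB_w(Xw-wX)\zeta
$$
gives (ii) for $\psi$.

Finally, $V:=\sum_hQ_h\otimes\xi_{v(h)}:\HH\to\HH\otimes K_{e^{-r}}$ is an equivariant isometry that intertwines each $w$, and $\Phi_r(a)=V^*(a\otimes1)V$. So (i) passes to $\psi\circ\Phi_r$. Part (ii) for $\psi\circ\Phi_r$ is part (ii) for $\psi$ applied to $(X\otimes1)V$, whose target is again $\Lambda$-free.
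\end{proof}

Fix a small $\tau>0$ and write $\Phi:=\Phi_\tau$. We next dilate $\Phi$. Give $\Omega:=\{\pm1\}^E$ the product measure in which each coordinate $\omega_h$ has mean $e^{-\tau}$. Then $\widetilde\HH:=\HH\otimes L^2(\Omega)$ is a pair, with $\Gt$ acting diagonally and $P$ acting on the first factor. We identify $\HH$ with the constant functions, and let $Z_0$ be the projection onto them. Let $\varphi_h$ be the normalization of $\omega_h-e^{-\tau}$, and put
$$
Z_1:=\sum_hQ_h\otimes[\varphi_h],\qquad Z_2:=1-Z_0-Z_1.
$$
These projections commute with $P$ and $\Gt$.

The commutant of $\Gt$ on $\widetilde\HH$ has a faithful normal semifinite trace $\Tr$, given by the operator trace of $p_1ap_1$. Its corner under $Z_0$ is $\MM$. Let $\widetilde\MM$ be the subalgebra of operators that are decomposable over $\Omega$. As the measure is $G$-invariant, $a\mapsto\Tr(Z_0aZ_0)$ is a trace on $\widetilde\MM$. Integration over $\Omega$ is a trace-preserving conditional expectation $\mathbb{E}:\widetilde\MM\to\MM$. The map $a\mapsto aZ_0$ is isometric for the $L^2$-norms, and we use it to make sense of $Z_ia$ for $a\in L^2(\widetilde\MM)$.

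Let $U(\omega):=\sum_h\big(\prod_{h''\in[o,v(h)]}\omega_{h''}\big)Q_h$. Conjugation by $U$ multiplies the $(h,h')$ block of an operator by the product of the signs along $[v(h),v(h')]$. So it defines a trace-preserving automorphism $\alpha$ of $\widetilde\MM$ with
$$
\alpha^2=\mathrm{id},\qquad\alpha(w)=w\quad(w\in W),\qquad\mathbb{E}\circ\alpha|_{\MM}=\Phi.
$$
For $a\in\MM$ put $D(a):=(\alpha(a)-\Phi(a))Z_0$.

\begin{lemma}\label{noise}
The pair $Z_2\widetilde\HH$ is $\Lambda$-free. For $\xi\in L^2(\MM)$, $a\in\MM$ and $l\geq0$:
\begin{enumerate}[(i)]
\item $\|Z_1\alpha(\xi)\|_2^2\leq2\tau\|\xi\|_2^2$;
\item $\|\alpha(\xi)-\xi\|_2^2\leq2\|(1-Z_0)\alpha(\xi)\|_2^2$;
\item $\|D(\Phi^l(a))\|\leq\|a\|/\sqrt{l+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The range of $Z_2$ is the orthogonal sum of the spaces $Q_h\HH\otimes\prod_{h'\in S}\varphi_{h'}$, where $S\subseteq E$ is finite and $S\not\subseteq\{h\}$. An element of $\Lambda$ that fixes $(h,S)$ has a power that fixes two edges. It is trivial by Lemma \ref{group lem}(i), as $\Lambda$ is torsion-free.

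The square of the $L^2$-norm is the sum of the squared Hilbert--Schmidt norms of the blocks $Q_h\xi Q_{h'}p_1$. A product of distinct signs has inner product at most $(1-e^{-2\tau})^{1/2}$ with $\varphi_h$ in absolute value, which gives (i). The same description shows that $\Phi$ is a positive contraction on $L^2(\MM)$. Hence
$$
\|\alpha(\xi)-\xi\|_2^2=2\|\xi\|_2^2-2\langle\Phi\xi,\xi\rangle\leq2\|\xi\|_2^2-2\|\Phi\xi\|_2^2,
$$
which is (ii).

For (iii), take $\zeta\in\HH$ and consider the function
$$
(\omega^0,\dots,\omega^l)\mapsto\mathrm{Ad}\big(U(\omega^0)\cdots U(\omega^l)\big)(a)\,\zeta
$$
on $\Omega^{l+1}$. Its norm is at most $\|a\|\|\zeta\|$. Its projections onto the mean-zero functions of the single variables $\omega^i$ are mutually orthogonal. As the $U(\omega)$ commute, each projection is a copy of $D(\Phi^l(a))\zeta$.
\end{proof}

Let $\psi$ be as in Lemma \ref{state}. Let $\psi_k:=\psi\circ\Phi^k$, and let $\mu_k\in L^2(\MM)$ be the square root of its density. Thus $\mu_{k+1}^2=\mathbb{E}(\alpha(\mu_k)^2)$. Put $f_k:=\|(1-Z_0)\alpha(\mu_k)\|_2$.

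\begin{lemma}\label{qv}
For every $n$ we have $\sum_{k<n}f_k^2\leq C+2n\tau$.
\end{lemma}

\begin{proof}
Fix $k$ and write $\mu:=\alpha(\mu_k)$. Define positive sesquilinear forms
$$
(a,b)_k:=\Tr(\mu_ka\mu_kb^*)\ \text{ on }\MM,\qquad(a,b)_\sim:=\Tr(\mu a\mu b^*)\ \text{ on }\widetilde\MM,
$$
where in the second formula $\Tr$ is the trace of $\widetilde\MM$. We use the monotonicity theorem of Uhlmann and Petz \cite{Uhl,Pet}: the quadratic form $\langle\Delta_\phi^{1/2}a\xi_\phi,a\xi_\phi\rangle$ of a normal state $\phi$ can only increase when $\phi$ is restricted to a von Neumann subalgebra containing $a$. Here it says that
$$
\mathcal{E}_k(a,b):=(a,b)_{k+1}-(a,b)_\sim
$$
is a positive form on $\MM$.

Fix $w\in W$. By Lemma \ref{state}(i) there are $x_k\in\MM$ with $w\mu_k=\mu_kx_k$ and $\|x_k\|\leq C$. As $\alpha$ fixes $w$,
\begin{equation}\label{tel1}
\mathcal{E}_k(w,w)=(w,w)_{k+1}-(w,w)_k.
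\end{equation}
For $a\in\MM$ we have
$$
(\alpha(x_k),a)_\sim=\Tr(w\mu^2a^*)=\Tr(w\mu_{k+1}^2a^*)=(x_{k+1},a)_{k+1}.
$$
Use this to expand $(\alpha(x_k)-x_{k+1},\alpha(x_k)-x_{k+1})_\sim\geq0$. The result is
\begin{equation}\label{tel2}
\mathcal{E}_k(x_{k+1},x_{k+1})\leq(x_k,x_k)_k-(x_{k+1},x_{k+1})_{k+1}.
\end{equation}
Moreover $\|w\mu\|_2=\|\mu x_{k+1}\|_2=1=(x_{k+1},w)_{k+1}$. Hence
$$
\|w\mu-\mu x_{k+1}\|_2^2=2\re\mathcal{E}_k(x_{k+1},w)\leq\mathcal{E}_k(w,w)+\mathcal{E}_k(x_{k+1},x_{k+1}).
$$
By \eqref{tel1} and \eqref{tel2}, the sum of these quantities over $k$ is at most $C$.

The polar decomposition of $\mu Z_0$ is $X\mu_{k+1}$, for an equivariant partial isometry $X:\HH\to\widetilde\HH$. Then $(Xw-wX)\mu_{k+1}=(\mu x_{k+1}-w\mu)Z_0$. Apply Lemma \ref{state}(ii) to $\psi_{k+1}$ and $Z_2X$, and sum over $k$. This gives $\sum_k\|Z_2\alpha(\mu_k)\|_2^2\leq C$. Lemma \ref{noise}(i) bounds the part under $Z_1$.
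\end{proof}

\begin{proof}[Proof of Proposition \ref{gap}]
Let $a\in\MM$ be self-adjoint. We have $\psi_k(a)=\langle\alpha(a)\alpha(\mu_k),\alpha(\mu_k)\rangle$ and $\psi_k(\Phi a)=\langle\alpha(a)\mu_k,\mu_k\rangle$. Since $\alpha$ is an involution,
\begin{align*}
\psi_k(a-\Phi a)&=\re\langle(\alpha(a)-a)\mu_k,\alpha(\mu_k)-\mu_k\rangle\\
&=\re\langle D(a)\mu_k,\alpha(\mu_k)\rangle+\re\langle(\Phi a-a)\mu_k,\alpha(\mu_k)-\mu_k\rangle.
\end{align*}
Given $j\geq1$, take $k=\lfloor j/2\rfloor$, $l=j-k$ and $a=\Phi^l(e)$. Note that $[D(a),w]=D(\Phi^l([e,w]))$. So Lemmas \ref{state}(ii) and \ref{noise}(iii) give $\|Z_2D(a)\mu_k\|_2\leq C\kappa/\sqrt j$. Split the first inner product according to $Z_1$ and $Z_2$, and use Lemma \ref{noise}. We obtain
$$
|\psi(\Phi^je-\Phi^{j+1}e)|\leq C\Big(\frac{\kappa f_k}{\sqrt j}+\sqrt{\frac\tau j}+f_k\|\Phi^{l+1}e-\Phi^le\|\Big).
$$
Sum over $r_0\leq j\tau<r_1$, using Cauchy--Schwarz and Lemma \ref{qv}. By Lemma \ref{schur}, $\|\Phi^{l+1}e-\Phi^le\|=O(\tau)$ in this range, so the third terms sum to $O(\sqrt\tau)$. Letting $\tau\to0$ gives
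$$
|\psi(\Phi_{r_0}e)-\psi(\Phi_{r_1}e)|\leq C\kappa\sqrt{\log(r_1/r_0)}+C\sqrt{r_1}.
$$
The proposition follows because $\langle e\zeta_0,\zeta_0\rangle\leq C\psi(e)$.
\end{proof}

\section{Cutting and capping representations}\label{cap sec}

In this section we show how to discard part of a pair and attach a null pair in its place. The first lemma produces the operator along which the two are glued.

\begin{lemma}\label{hb}
Let $(\HH,\pi,\rho)$ be a pair on which $N_t$ acts faithfully, and let $a\in\MM$ be a positive contraction. Let $\epsilon>0$, and suppose that $aT^\pi a\leq\epsilon$ for every negative test of length $m$. Then there are a null pair $(\HH',\pi',\rho')$ of the same flux and an equivariant operator $V:\HH\to\HH'$ such that
$$
\|V^*\pi'(w_i)V-a\pi(w_i)a\|\leq3\epsilon\qquad(0\leq i\leq m).
$$
\end{lemma}

\begin{proof}
The tuples $(V^*\pi'(w_i)V)_{i\leq m}$ that come from null pairs form a convex cone in $\MM^{m+1}$. We claim that it is weak-$*$ closed. By the Krein--\v{S}mulian theorem it suffices to treat bounded nets. As $w_0=1$, the corresponding completely positive maps $P^+\to\MM$ are then bounded, so they have a point-weak-$*$ cluster point. Its minimal Stinespring dilation carries a commuting normal representation of $N_t$ for which the Stinespring operator is equivariant \cite[Theorem 1.3.1]{Arv1}. For a dense set of vectors in the dilation, the associated functional on $P\otimes_{\max}C^*(\Gt)$ is a bounded pointwise limit of functionals that vanish on $y$. So the dilation is null, which proves the claim.

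If the conclusion fails, there are normal functionals $\phi_i$ with $\sum_i\|\phi_i\|\leq1$ such that $\re\sum_i\phi_i$ is non-positive on the cone and
$$
\re\sum_i\phi_i(a\pi(w_i)a)>3\epsilon.
$$
Write $\phi_i=\langle\,\cdot\,\zeta_i,\zeta_i'\rangle$ on $\HH\otimes\ell^2$, with $\|\zeta_i\|^2=\|\zeta_i'\|^2=\|\phi_i\|$. Let $\zeta$ be the direct sum of all these vectors, viewed in $\HH\otimes\ell^2$. Then $\|\zeta\|^2\leq2$, and $\phi_i=\langle\,\cdot\,b_i\zeta,\zeta\rangle$ for contractions $b_i\in1\otimes\mathcal{B}(\ell^2)$. Let $q\in N_t\,\overline\otimes\,\mathcal{B}(\ell^2)$ be the projection onto $\overline{\MM\zeta}$. Replacing $b_i$ by $qb_iq$ does not change $\phi_i$.

Every module $\HH'$ embeds in a multiple of $\HH$. So the vectors $V\zeta$, with $V:\HH\to\HH'$ equivariant, are dense in $q(\HH'\otimes\ell^2)$. Hence $(b_i)$ is a negative test. But then $3\epsilon<\langle T^\pi a\zeta,a\zeta\rangle\leq2\epsilon$, a contradiction.
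\end{proof}

We now work with sequences of pairs, and usually drop the index. A relation between bounded sequences of operators holds \emph{in the limit} if it holds modulo sequences that tend to zero in norm.

\begin{proposition}\label{cap}
Assume that $P$ is weakly semiprojective. Let $(\HH_k,\pi_k,\rho_k)$ be pairs of flux $t_k$ on which $N_{t_k}$ acts faithfully, and let $\sigma_k\in\MM_k$ be positive contractions. Suppose that the following hold in the limit:
\begin{enumerate}[(i)]
\item $\sigma$ commutes with $\pi(P)$;
\item $\sigma(1-\sigma)(T^\pi)_+=0$ for every sequence of negative tests of a fixed length;
\item $y^\pi\sigma$ is a non-zero projection, and $(y-y_j)^\pi\sigma=0$ for all $j$.
\end{enumerate}
Then infinitely many of the $t_k$ are admissible.
\end{proposition}

\begin{proof}
Let $g:[0,1]\to[0,1]$ be continuous, with $g(0)=g(1)=0$ and $g=1$ on $[1/3,2/3]$. Put $a:=g(\sigma)$. By (i) and (ii), $aT^\pi a\leq0$ in the limit for every sequence of negative tests of a fixed length. Apply Lemma \ref{hb}, with $m$ tending to infinity slowly. We get null pairs $(\HH'_k,\pi'_k,\rho'_k)$ and equivariant operators $V_k$ with $V^*\pi'(x)V=a^2\pi(x)$ in the limit, for all $x\in P^+$. Expanding $|\pi'(x)V-V\pi(x)|^2$ shows that, in the limit,
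$$
V^*V=a^2,\qquad\pi'(x)V=V\pi(x).
$$

Let $\ell^2_+:=\C\delta_0\oplus\ell^2$, and let $R$ be a projection in $\mathcal{B}(\ell^2)$ of infinite rank and corank. There is a norm continuous path of projections $(R_u)_{u\in[0,1]}$ in $\mathcal{B}(\ell^2_+)$ with $R_u=R$ for $u\leq1/3$ and $R_u=R+[\delta_0]$ for $u\geq2/3$. Put $f(u):=R_u-R$. Functional calculus gives an operator $f(\sigma)$ on $\HH\otimes\ell^2_+$. Define
$$
\HH'':=\HH\oplus(\HH'\otimes\ell^2),\qquad\pi'':=\pi\oplus(\pi'\otimes1),
$$
let $\widehat V:=1\oplus(V\otimes1):\HH\otimes\ell^2_+\to\HH''$, and put
$$
p:=(0\oplus(1\otimes R))+\widehat Vf(\sigma)\widehat V^*.
$$
Outside $[1/3,2/3]$ the function $f$ takes values in $\C[\delta_0]$. Hence $\widehat V^*\widehat Vf(\sigma)=f(\sigma)$ in the limit. Also $\widehat V$ intertwines the two copies of $R$, and $Rf+fR+f^2=f$. So in the limit $p$ is a projection. It is equivariant, and in the limit it commutes with $\pi''(P)$.

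Thus $x\mapsto p\pi''(x)p$ is a $*$-homomorphism from $P$ to $\prod_k\MM_k''/\bigoplus_k\MM_k''$, where $\MM_k''$ is the commutant of $\Gt$ on $\HH_k''$. Lift it to $*$-homomorphisms $\beta_k:P\to\MM_k''$. These define pairs of flux $t_k$, and $x^\beta=x^{\pi''}p$ in the limit for all $x\in P\otimes_{\max}C^*(\Gt)$.

By (iii), $\sigma$ acts as a projection under $y^\pi$. So $(y^\pi\otimes1)f(\sigma)=y^\pi\sigma\otimes[\delta_0]$ in the limit. As $\pi'$ is null, it follows that in the limit
$$
y^\beta=y^\pi\sigma\oplus0\neq0,\qquad(y-y_j)^\beta=(y-y_j)^\pi\sigma\oplus0=0.
$$
The left sides are sequences of projections. Therefore $(y-y_j)^{\beta_k}=0$ for all large $k$, and $y^{\beta_k}\neq0$ for infinitely many $k$.
\end{proof}

\section{Changing the flux}\label{def sec}

In this section we construct pairs and contractions to which Proposition \ref{cap} applies. Throughout, $s\in(0,1/4)$, $z:=1-s$ and $K:=K_z$. The letter $C$ now denotes absolute constants.

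Let $x$ be a vertex, and let $h$ be an edge with endpoints $u=v(h)$ and $u'$. Put
$$
f^x_h:=(1-z^2)^{-1/2}\begin{cases}\xi_{u'}-z\xi_u&\text{if $x$ is closer to $u$,}\\ z\xi_{u'}-\xi_u&\text{if $x$ is closer to $u'$.}\end{cases}
$$
This unit vector is orthogonal to $\xi_{x'}$ whenever $x'$ is on the same side of $h$ as $x$. It follows that $\xi_x$ and the $f_h^x$ form an orthonormal basis of $K$, which depends equivariantly on $x$. We call it the \emph{$x$-basis}. We say that $\xi_x$ has \emph{centre} $x$, and that $f_h^x$ has centre $v(h)$. Let $I_x:\ell^2(E)\to K$ be the isometry $\delta_h\mapsto f_h^x$.

\begin{lemma}\label{bases}
Let $x$ and $x'$ be vertices.
\begin{enumerate}[(i)]
\item For $0<r\leq1$, let $m_{x,r}$ be the diagonal operator $e^{-r\,d(x,v(h))/2}$ on $\ell^2(E)$. Then $\|(I_{x'}-I_x)m_{x,r}\|\leq2\sqrt{s/r}$.
\item Let $\phi$ be an $L$-Lipschitz map from the vertices to the unit sphere of a Hilbert space. Let $J_x^\phi$ be the isometry that sends each vector $b$ of the $x$-basis to $b\otimes\phi(\text{centre of }b)$. Then $\|J_x^\phi-J_{x'}^\phi\|\leq CL/s^2$.
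\end{enumerate}
\end{lemma}

\begin{proof}
We have $f_h^x=f_h^{x'}$ unless $h$ lies on $[x,x']$. If it does, their inner product is $z$. So the squared Hilbert--Schmidt norm of the operator in (i) is at most $2s\sum_{k\geq0}e^{-rk}\leq4s/r$.

For (ii), let $x=x_0,\dots,x_n=x'$ be the geodesic. The two isometries agree on the orthogonal complement of $\xi_{x_0},\dots,\xi_{x_n}$. On the span of these vectors the two bases are, up to sign,
$$
a_0=\xi_{x_0},\quad a_i=\frac{\xi_{x_i}-z\xi_{x_{i-1}}}{\sqrt{1-z^2}}\qquad\text{and}\qquad b_n=\xi_{x_n},\quad b_j=\frac{\xi_{x_j}-z\xi_{x_{j+1}}}{\sqrt{1-z^2}}.
$$
The inner product $\langle a_i,b_j\rangle$ is $0$ for $j<i-1$, is $-z$ for $j=i-1$, and lies in $[0,z^{j-i}]$ for $j\geq i$. The centres of $a_i$ and $b_j$ are at distance at most $|i-j|+2$. Schur's test therefore bounds the difference by $L\sum_{k\in\Z}(|k|+2)z^{|k|}\leq CL/s^2$.
\end{proof}

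For $\eta\in\R$, let $\mathcal{F}_\eta$ be the Hilbert space spanned by coherent states $\nu_n$, $n\in\Z^2$, with
$$
\langle\nu_n,\nu_{n'}\rangle=\exp\big(-|\eta|\,|n-n'|^2/2+i\eta\,n\wedge n'\big).
$$
The formula $(g,l)\nu_n:=e^{i\eta(l+a_g\wedge\epsilon_gn)}\nu_{gn}$ defines a unitary representation of $\Gt$ in which $c=e^{i\eta}$. Note that $\|[\nu_n]-[\nu_{n'}]\|\leq|\eta|^{1/2}|n-n'|$.

Let $t$ be admissible, and let $(H,\pi_0,\rho_0)$ be a pair that shows this. After adding a summand on which $P$ acts as zero, we may assume that $H$ has a covariant partition $(p_g)_{g\in G}$. Put
$$
\HH:=H\otimes K\otimes K\otimes\mathcal{F}_\eta,\qquad\pi:=\pi_0\otimes1.
$$
Let $\Gt$ act diagonally, through its $i$th coordinate on the $i$th copy of $K$. This is a pair of flux $t+\eta$ on which $N_{t+\eta}$ acts faithfully.

Fix $i\in\{1,2\}$. Over $p_g$, where $g=(g_1,g_2)$, we use the $g_io$-basis in the $i$th copy of $K$. Leaving the other tensor factors implicit, define
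$$
I^{(i)}:=\sum_gp_g\otimes I_{g_io},\qquad Q_h^{(i)}:=\sum_gp_g\otimes[f_h^{g_io}],\qquad\Pi_i:=\sum_gp_g\otimes[\xi_{g_io}],
$$
and let $\pi_i(a):=I^{(i)}(\pi_0(a)\otimes1)I^{(i)*}$ for $a\in P$. The isometry $I^{(i)}$ is equivariant and has range $(1-\Pi_i)\HH$. On this range, $\pi_i$ is a pair of the kind considered in Section \ref{gap sec}. We write $\Phi_r^{(i)}$ and $n^{(i)}_{x,r}$ for the objects defined there, and extend $n^{(i)}_{x,r}$ by zero to $\HH$.

Let $V_r^{(i)}:=\sum_gp_g\otimes J^\phi_{g_io}$, where $\phi(x)=\xi_x\in K_{e^{-r}}$. This isometry $\HH\to\HH\otimes K_{e^{-r}}$ intertwines $\Pi_i$ with $\Pi_i\otimes1$, and it implements $\Phi_r^{(i)}$ on $(1-\Pi_i)\HH$.

Applying $\chi$ to the centres in the two copies of $K$ defines a $\Z^2$-valued diagonal operator $\Xi$ on $H\otimes K\otimes K$. Its spectral projections form a covariant partition. Hence
$$
q:=\sum_{n\in\Z^2}1_{\{n\}}(\Xi)\otimes[\nu_n]
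$$
is a projection in $\MM$. It commutes with all the $p_g$, $Q_h^{(i)}$ and $\Pi_i$. Finally, let $\iota:H\to\HH$ be the isometry $\zeta\mapsto\zeta\otimes\xi_o\otimes\xi_o\otimes\nu_0$.

\begin{lemma}\label{q lem}
Given $s$ and $\epsilon>0$, there is $\eta_0>0$, independent of $t$ and $H$, such that for $|\eta|<\eta_0$ and all $a\in P$,
$$
\|[q,\pi(a)]\|\leq\epsilon\|a\|,\qquad\|q(1\otimes[\xi_o]\otimes[\xi_o]\otimes1)-\iota\iota^*\|\leq\epsilon.
$$
\end{lemma}

\begin{proof}
Let $\theta\in\R^2$, and apply Lemma \ref{bases}(ii) to the scalar functions $e^{i\theta_1\chi}$ and $e^{i\theta_2\chi}$. It shows that $e^{i\theta\cdot\Xi}$ is within $C|\theta|/s^2$ of a unitary that acts only on $K\otimes K$ and fixes $\xi_o\otimes\xi_o$.

Integrate against a Fej\'er kernel. We obtain a finite set $S\subseteq\Z^2$, depending only on $s$ and $\epsilon$, with two properties. First, $\pi(a)$ is within $\epsilon\|a\|/4$ of a sum $\sum_{n\in S}a_n$, where $a_n$ acts trivially on $\mathcal{F}_\eta$, shifts $\Xi$ by $n$, and has norm at most $\|a\|$. Second, $1-1_S(\Xi)$ has norm at most $\epsilon/4$ on $H\otimes\xi_o\otimes\xi_o$. For $n\in S$ we have $\|[q,a_n]\|\leq|\eta|^{1/2}|n|\|a\|$ and $\|[\nu_n]-[\nu_0]\|\leq|\eta|^{1/2}|n|$. Both estimates follow.
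\end{proof}

We now build the almost central contraction. A \emph{unitary letter} is one of the operators
$$
\pi(w_l),\quad\pi_1(w_l),\quad\pi_2(w_l),\quad2\Pi_1-1,\quad2\Pi_2-1,\quad2q-1\qquad(l\geq0).
$$
An \emph{$i$-letter} is $\Pi_i$ or one of the operators $\frac12(\pi(w_l)-\pi_i(w_l))$. All letters are contractions in $\MM$, and the $i$-letters are linear combinations of unitary letters.

\begin{lemma}\label{letters}
Let $i\in\{1,2\}$ and $0<r\leq1$. Write $n=n^{(i)}_{x,r}$ for any vertex $x$, and $V=V_r^{(i)}$. Every letter $b$ satisfies
$$
\|[n,b]\|\leq C\sqrt{s/r},\qquad\|Vb-(b\otimes1)V\|\leq C\sqrt r/s^2.
$$
Every $i$-letter $b$ also satisfies $\|nb\|\leq C\sqrt{s/r}$.
\end{lemma}

\begin{proof}
The operators $\pi_i(w_l)$, $\Pi_1$, $\Pi_2$ and $q$ commute with $n$ and intertwine with $V$ exactly. For the first of these, recall that it is a scalar under $\Pi_i$.

Each remaining unitary letter $b$ acts trivially on the $i$th copy of $K$. Write $I=I^{(i)}$ and $m=m_{x,r}$, so that $n=ImI^*$. By Lemma \ref{bases}(i), $mI^*$ is within $2\sqrt{s/r}$ of $1\otimes mI_x^*$, which intertwines $b$ with itself. Hence $nb$ and $bn$ are both within $4\sqrt{s/r}$ of $I(b\otimes m)I^*$. For $b=\pi(w_l)$ this last operator is $n\pi_i(w_l)$. Since also $n\Pi_i=0$, we have all the claims about $n$.

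By Lemma \ref{bases}(ii) with $L=\sqrt{2r}$, the isometry $V$ is within $C\sqrt r/s^2$ of $1\otimes J_o^\phi$. The latter intertwines with $b$.
\end{proof}

Regard the letters as formal symbols, and fix positive weights $\gamma(b)$ with sum $1/2$, independent of all parameters. Extend $\gamma$ multiplicatively to words. Define
$$
Y:=\sum_u\gamma(u)\,uu^*,\qquad e:=\frac{\log(1+s^{-1/2}Y)}{\log(1+s^{-1/2})},
$$
where $u$ runs over the words that contain at least one $1$-letter and at least one $2$-letter. Both $Y$ and $e$ are positive contractions in $\MM$.

\begin{lemma}\label{e lem}
Let $r_0:=s^6$ and $r_1:=s^{1/4}$, and put $e_i:=(1-\Pi_i)e(1-\Pi_i)$.
\begin{enumerate}[(i)]
\item $\|(1-e)Y\|\leq C/\log(1/s)$.
\item For each letter $b$ there is a constant $C_b$, depending only on the weights, such that $\|[e,b]\|\leq C_b/\log(1/s)$.
\item $\|n^{(i)}_{x,r_1}en^{(i)}_{x,r_1}\|\leq Cs^{1/4}$ for all $x$, and $\|\Phi^{(i)}_{r_1}(e_i)\|\leq Cs^{1/4}$.
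\item $\|e_i-\Phi^{(i)}_{r_0}(e_i)\|\leq Cs^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $x\log(2/x)$ is bounded on $(0,1]$.

For a unitary letter $b$ we have $bYb^*\leq Y/\gamma(b)$. As the logarithm is operator monotone,
$$
beb^*-e\leq\frac{\log(1/\gamma(b))}{\log(1+s^{-1/2})}.
$$
The adjoint of $b$ is also a unitary letter, so there is a matching lower bound. This gives (ii).

For (iii), let $n=n^{(i)}_{x,r_1}$, and let $u$ be a word in the sum defining $Y$. Move $n$ through $u$ until it reaches an $i$-letter. Lemma \ref{letters} gives $\|nu\|\leq C|u|\sqrt{s/r_1}$. The words of length $l$ have total weight $2^{-l}$, so $\|nYn\|\leq Cs/r_1$. Now use $e\leq s^{-1/2}Y$ and Lemma \ref{schur}.

For (iv), let $V=V^{(i)}_{r_0}$. In the same way, $\|VY-(Y\otimes1)V\|\leq C\sqrt{r_0}/s^2=Cs$. We have
$$
\log(1+s^{-1/2}Y)=\int_{s^{1/2}}^\infty\big(x^{-1}-(x+Y)^{-1}\big)\,dx.
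$$
So the resolvent identity gives $\|Ve-(e\otimes1)V\|\leq Cs^{1/2}$. Multiply by $V^*$ and compress by $1-\Pi_i$.
\end{proof}

\begin{proposition}\label{step}
Assume that $P$ is weakly semiprojective. If the $t_k$ are admissible and $\eta_k\to0$, then $t_k+\eta_k$ is admissible for infinitely many $k$.
\end{proposition}

\begin{proof}
Carry out the construction above for each $k$. Choose $s_k\to0$ so slowly that the errors in Lemma \ref{q lem} tend to zero. All relations below are in the limit. We check the hypotheses of Proposition \ref{cap} for $\sigma:=qeq$.

By Lemma \ref{e lem}, $e$ commutes with the unital $C^*$-algebra $\mathcal{C}$ generated by the letters, and $(1-e)Y=0$. So $\sigma=qe$. By Lemma \ref{q lem} it commutes with $\pi(P)$, which is hypothesis (i).

We will use the following observation twice. Let $\mathcal{D}$ be a unital $C^*$-algebra that commutes with $\mathcal{C}$ and $e$. In an irreducible representation of $C^*(\mathcal{C},e,\mathcal{D})$, the element $e$ is a scalar. If this scalar is not $1$, then $Y$ vanishes, and so does every word that occurs in $Y$. Thus the ideals generated by the $1$-letters and by the $2$-letters have zero product, and one of them is zero. In other words,
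\begin{equation}\label{dich}
\text{either $e=1$, or for some $i$ we have $\pi=\pi_i$ and $\Pi_i=0$.}
\end{equation}

Take a sequence of negative tests of a fixed length. Apply Proposition \ref{gap} to $e_i$ and to the pair $\pi_i$ on $(1-\Pi_i)\HH$, with $r_0$ and $r_1$ as in Lemma \ref{e lem}. We have $\kappa=O(1/\log(1/s))$ and $\log(r_1/r_0)=O(\log(1/s))$. So for each fixed $\epsilon$ the bound tends to zero. Hence
$$
e(1-\Pi_i)(T^{\pi_i})_+=0.
$$
Let $\mathcal{D}$ be generated by the coefficients of the tests. Then \eqref{dich} shows that $e(1-e)(T^\pi)_+$ vanishes in every irreducible representation, so it is zero. As $\sigma(1-\sigma)=qe(1-e)$, this gives hypothesis (ii).

It remains to check (iii). Let $B_i$ be the projection onto $f^o_{h_0}$ in the $i$th copy of $K$. The group $\Lambda$ fixes $\xi_o$ and $f_{h_0}^o$, and permutes the rest of the $o$-basis freely. So Lemma \ref{data}(i) gives
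\begin{equation}\label{y form}
y^\pi(1-B_1)(1-B_2)=y^{\pi_0}\otimes[\xi_o]\otimes[\xi_o]\otimes1.
\end{equation}
For the same reason $y^{\pi_i}\leq Q^{(i)}_{h_0}$. Since $\|f_{h_0}^x-f_{h_0}^o\|\leq\sqrt{2s}$ for all $x$, we have $Q_{h_0}^{(i)}=B_i$ in the limit. Every unitary letter commutes with one of these two projections, so $B_i$ commutes with $\mathcal{C}$. Lemma \ref{e lem}(iii) with $x=o$ gives $eB_i=0$.

Apply \eqref{dich} with $\mathcal{D}$ generated by $B_1$, $B_2$ and $\rho(F)$. In the second alternative, $y^\pi=y^{\pi_i}\leq B_i$. It follows that $y^\pi(1-B_1)(1-B_2)(1-e)=0$. Therefore $y^\pi e$ is the projection in \eqref{y form}. Lemma \ref{q lem} now gives
$$
y^\pi\sigma=\iota\,y^{\pi_0}\iota^*,
$$
which is a non-zero projection.

The vectors $\xi_o\otimes\xi_o\otimes\nu_0$ are asymptotically $\Gt$-invariant. So $x^\pi\iota=\iota x^{\pi_0}$ for all $x\in P\otimes_{\max}C^*(\Gt)$. Hence
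$$
(y-y_j)^\pi\sigma=(y-y_j)^\pi y^\pi\sigma=\iota\,(y-y_j)^{\pi_0}\iota^*=0.\qedhere
$$
\end{proof}

\section{Back to inductive limits}\label{main sec}

In this section we deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $A$ is an inductive limit of weakly semiprojective algebras, and take $P$ as in Lemma \ref{data}. There is $\eta_0>0$ such that $t+\eta$ is admissible whenever $t$ is admissible and $|\eta|<\eta_0$; otherwise we could choose sequences contradicting Proposition \ref{step}. Since $0$ is admissible, every real number is. This contradicts Lemma \ref{data}(ii).

The listed properties of $G$ are standard. We have $G_0\cong(M*M)\rtimes\Lambda$. So $G_0$ is finitely presented and exact, and it is residually finite by Mal'cev's theorem on split extensions. It is torsion-free, and it is acylindrically hyperbolic by Lemma \ref{group lem}(i). It is therefore $C^*$-simple with a unique trace \cite[Theorem 2.35]{DGO}. These properties pass to $G_0\times G_0$ and to its finite index subgroups; for the last two, see \cite{BH}.
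\end{proof}

\begin{proof}[Proof of Corollary \ref{main cor}]
The algebras in (i), (ii) and (iv) lie between $C^*(G)$ and $C^*_r(G)$. In case (iv) this uses residual finiteness. For (iii), send $g$ to $\lambda_g\otimes p$, where $p\in B$ is a non-zero projection, and represent $B$ faithfully on $\ell^2$. So Theorem \ref{main} applies in every case. The statement about shape domination then follows from Thiel's theorem \cite{Th2} quoted in the introduction.
\end{proof}

\end{document}
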